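\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{label={\upshape(\roman*)}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\F}{\mathbf F}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Qp}{\mathbf Q_p}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\Qpbar}{\overline{\mathbf Q}_p}
\newcommand{\bD}{\mathbf D}
\newcommand{\bt}{\mathbf t}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
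\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Xbar}{\overline{\cX}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\ru}{{\underline r}}
\newcommand{\au}{{\underline a}}
\newcommand{\vo}{v^{\mathrm{out}}}
\newcommand{\vm}{v^{\mathrm{mid}}}
\newcommand{\vi}{v^{\mathrm{in}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ch}{ch}

\title[Breuil--M\'ezard for irregular weights]{A Breuil--M\'ezard formula for irregular weights in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
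Let $K/\Qp$ be unramified, with $p\ge 23$. Over the generic part of the Emerton--Gee stack, we compute the cycle of the special fiber of the stack of two-dimensional crystalline representations of any Hodge type. The weights may be irregular and arbitrarily large. For each set of irregular embeddings only finitely many components occur. They are labeled by elements of a basis of the Grothendieck group of $\GL_2(\F_q)$, and their multiplicities are the coordinates of a Weyl module in this basis. We also determine the inclusions among these loci. The proof is local: we deform the Frobenius until the multiplicity becomes a count of hypergeometric equations with trivial monodromy.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results and reductions}
Fix a prime $p\ge23$ and an unramified extension $K/\Qp$ of degree $f\ge1$, and put $q=p^f$. Let $\cX$ be the Emerton--Gee stack of rank two \'etale $(\varphi,\Gamma)$-modules \cite{EG}. Its $\Fpbar$-points are the representations $\rhobar:G_K\to\GL_2(\Fpbar)$. Our subject is the locus of those $\rhobar$ that have a crystalline lift with prescribed Hodge--Tate weights.

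We use the conventions of \cite{KLS}. The embeddings $\kappa_i:\F_q\to\Fpbar$ and the fundamental characters $\omega_i$ are indexed by $\Z/f\Z$ so that $\omega_{i+1}^p=\omega_i$, and the cyclotomic character has weight $-1$.

\begin{defn}
A \emph{Hodge type} $\ru$ is a tuple of pairs of integers $r_i=(r_{i,1},r_{i,2})$ with $r_{i,1}\ge r_{i,2}$. Put $\gap(x,y)=|x-y|$. The \emph{irregular set} of $\ru$ is $S=\{i:\gap(r_i)=0\}$. Two types are \emph{equivalent} if their difference is $(h_i,h_i)_i$ with $\prod\omega_i^{h_i}=1$.
\end{defn}

If $S=\Z/f\Z$ then the crystalline representations are twists of unramified ones. We exclude this case and put $m=f-\#S\ge1$. The crystalline stack of type $\ru$ has a special fiber $\Xbar(\ru)$, which is equidimensional of dimension $m$ \cite[\S4.8]{EG}. The $\Fpbar$-points of its underlying reduced stack $\cZ(\ru)$ are the $\rhobar$ with a crystalline lift of type $\ru$. Both stacks depend only on the equivalence class of $\ru$, and we always choose a representative with $r_i=(0,0)$ for $i\in S$.

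For $S=\varnothing$, the Breuil--M\'ezard conjecture \cite{BM,EG} predicts the cycle of $\Xbar(\ru)$. For $K=\Qp$ it was proved using the $p$-adic Langlands correspondence; see \cite{Ki2,Pa}. For $f>1$ the results known to us require weights that are small compared with $p$ \cite{GK,CEGS,Ba1,LLLM,FLH}, apart from certain cases over $\mathbf Q_{p^2}$ \cite{Ma}. Bhatt, Gee and Kisin \cite{BGK} give a necessary condition on $\rhobar^{\mathrm{ss}}$ in all weights.

The case $S\ne\varnothing$ arises from Hilbert modular forms of partial weight one \cite{DS}. When all gaps are at most $p$, the irregular loci $\cZ(\ru)$ are irreducible \cite{BBH} (see also \cite{Ba2}), and Kansal, Levin and Savitt \cite{KLS} classify the inclusions among them. For larger gaps we know of no description in the literature, even a conjectural one. These loci have positive codimension in $\cX_{\mathrm{red}}$, so there is no finite list to which their components must obviously belong. We find such a list, and the multiplicities, over the generic part of $\cX$.

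\begin{defn}
For $i\notin S$ let $i^-$ be the preceding index outside $S$, with $1\le i-i^-\le f$, and put $q_i=p^{i-i^-}$. A type $\au$ with irregular set $S$ is \emph{restricted} if $\gap(a_i)\le q_i$ for all $i\notin S$. It is \emph{generic} if it is restricted and
\[ \gap(a_i)=\sum_{0\le j<i-i^-}g_{i-j}\,p^j\quad(i\notin S),\qquad\text{with } 10\le g_j\le p-11\text{ for all }j.\]
Let $\cU\subset\cX_{\mathrm{red}}$ be the complement of the loci $\cZ(\ru)$ for which all gaps lie in $[1,p]$ and some gap lies outside $[11,p-11]$.
\end{defn}

By \cite{GLS}, the open substack $\cU$ contains every reducible $\rhobar$ whose two characters have ratio $\prod\omega_i^{g_i}$ on inertia with $11\le g_i\le p-12$.

To a Hodge type we attach the representation
\[ V(\ru)=\bigotimes_{i\notin S}\bigl({\det}^{r_{i,2}}\otimes\Sym^{\gap(r_i)-1}\F_q^2\bigr)\otimes_{\kappa_i}\Fpbar \]
of $\GL_2(\F_q)$. Fix $S$, and let $\au$ run over the restricted types with irregular set $S$, up to equivalence. The $V(\au)$ then form a basis of the Grothendieck group (Proposition~\ref{prop:trace}). For $S=\varnothing$ they are the Serre weights; otherwise most of them are reducible. For $\ru$ with irregular set $S$, define integers $m_\au(\ru)$ by
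\[ [V(\ru)]=\sum_\au m_\au(\ru)\,[V(\au)].\]

\begin{thm}\label{thm:main}
Let $\ru$ be any Hodge type, with irregular set $S$. Then
\[ [\Xbar(\ru)]\big|_{\cU}=\sum_\au m_\au(\ru)\,[\cZ(\au)\cap\cU] \]
as cycles of dimension $m$, where $\au$ runs over the restricted types with irregular set $S$ up to equivalence. The non-empty $\cZ(\au)\cap\cU$ are irreducible and pairwise distinct. For these, $\au$ is generic and $m_\au(\ru)\ge0$.
\end{thm}

This is an equality of cycles, not only of their classes. Pulling it back to versal rings gives the corresponding formula for Hilbert--Samuel multiplicities of crystalline lifting rings at each $\rhobar\in\cU$. The special case $S=\varnothing$ is the crystalline Breuil--M\'ezard conjecture on $\cU$, in all weights.

For an irregular example, suppose that $0$ is the only index outside $S$, so that $q_0=q$. If $r_0=(u+q-1,0)$ with $3\le u<q$, then the sum has three terms, with $a_0=(u,0)$, $(u-1,1)$ and $(q,u-1)$.

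For generic $\au$, let $\chi_1,\chi_2$ denote characters of $G_K$ that restrict to $\prod\omega_i^{-a_{i,2}}$ and $\prod\omega_i^{-a_{i,1}}$ on inertia. Lemma~\ref{lem:formal} gives explicit linear coordinates $(\bar b_i)_{i\in\Z/f\Z}$ on $\Ext^1(\chi_2,\chi_1)$.

\begin{cor}\label{cor:lifts}
A representation $\rhobar\in\cU$ has a crystalline lift of type $\ru$ if and only if it has one of some restricted type $\au$, with the same irregular set, for which $m_\au(\ru)>0$. A reducible $\rhobar\in\cU$ has a crystalline lift with irregular set $S$ if and only if $\bar b_i=0$ for all $i\in S$.
\end{cor}

Thus all inclusions among crystalline loci in $\cU$ are determined by those between restricted types. These come from a single operation.

\begin{defn}
Let $i\notin S$ and $j=i^-\ne i$. A \emph{merger} of $\au$ at $j$ replaces $a_j$ by $(0,0)$, and replaces $a_i$ by the decreasing rearrangement of either $a_i+q_i(a_{j,1},a_{j,2})$ or $a_i+q_i(a_{j,2},a_{j,1})$.
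\end{defn}

\begin{thm}\label{thm:poset}
Let $\au,\au'$ be restricted, with $\cZ(\au)\cap\cU\neq\varnothing$. Then $\cZ(\au)\cap\cU\subseteq\cZ(\au')$ if and only if, up to equivalence, $\au$ is obtained from $\au'$ by a sequence of mergers through restricted types.
\end{thm}

\begin{remark}
We do not determine the cycles outside the generic range, and we have not optimized the constant $10$. Irregular types with gaps at most $p$ are never generic, so our results complement those of \cite{KLS} and do not contain them. Their three operations are, however, formally inverse to ours. The formulas for a merger of $j$ into $j+1$ turn each of their types $\mu_j(\ru)$, $\theta_j(\ru)$, $\nu_j(\ru)$, when the operation is valid, into the type with $(0,0)$ at $j$ and $pr_j+r_{j+1}$ at $j+1$.
\end{remark}

We now reduce Theorem~\ref{thm:main} to a count. For generic $\au$ with irregular set $S$, let $\cC(\au)$ be the closure of the locus of extensions of $\chi_2$ by $\chi_1$ with $\bar b_i=0$ for $i\in S$, the unramified parts of the characters being arbitrary. It is irreducible of dimension $m$, and its general point is non-split (\S\ref{ss:formal}).

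\begin{defn}\label{def:T}
Let $\cT(\ru,\au)$ be the set of tuples $(\nu_i)_{i\notin S}$ of pairs of integers with the following property. For each $i\notin S$, consider the three pairs
\[ \nu_i+(1,0),\qquad r_i,\qquad q_i\nu_{i^-}+a_i. \]
The sum of the entries of the third is one less than the sum of the entries of the first two, and the gap of each is strictly less than the sum of the other two gaps.
\end{defn}

The set $\cT(\ru,\au)$ is finite because every $q_i>1$.

\begin{thm}\label{thm:technical}
Let $\au$ be generic, and let $\ru$ have the same irregular set $S$.
\begin{enumerate}
\item If an extension of $\chi_2$ by $\chi_1$ lies on $\cZ(\ru)$, then $\bar b_i=0$ for all $i\in S$.
\item The multiplicity of $\cC(\au)$ in the cycle of $\Xbar(\ru)$ is $\#\cT(\ru,\au)$.
\item We have $\#\cT(\ru,\au)=m_\au(\ru)$.
\end{enumerate}
\end{thm}

\begin{prop}
Theorem~\ref{thm:technical} implies Theorem~\ref{thm:main} and Corollary~\ref{cor:lifts}.
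\end{prop}

\begin{proof}
The loci with all gaps in $[1,p]$ cover $\cX_{\mathrm{red}}$ \cite{EG}. So a reducible $\rhobar\in\cU$ has a crystalline lift with gaps $u_i\in[11,p-11]$. By Fontaine--Laffaille theory the ratio of its characters is $\prod\omega_i^{\pm u_i}$ on inertia. After carrying, this is $\prod\omega_i^{g_i}$ with $g_i\in\{u_i,u_i-1,p-u_i,p-1-u_i\}$. Hence $\rhobar$ is an extension of $\chi_2$ by $\chi_1$ for some generic $\au$ with irregular set $S$. If $\rhobar\in\cZ(\ru)$, then $\rhobar\in\cC(\au)$ by (i).

Irreducible representations form finitely many families of dimension $0$. So every component of $\cZ(\ru)$ that meets $\cU$ is some $\cC(\au)$. Inequivalent $\au$ give distinct $\cC(\au)$, since a non-split extension determines its ordered pair of characters. By (ii) and (iii), the cycle of $\Xbar(\ru)$ on $\cU$ is the sum of $m_\au(\ru)[\cC(\au)\cap\cU]$ over generic $\au$.

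Now take $\ru$ restricted. We find that $\cZ(\au)\cap\cU$ equals $\cC(\au)\cap\cU$ if $\au$ is generic, and is empty otherwise. Both statements follow.
\end{proof}

We prove (i) in \S\ref{sec:support} by comparing an explicit overconvergence estimate with the triviality of the $\Gamma$-action on $D_{\mathrm{cris}}$. For (ii) we keep only the connection defined by $\Gamma$, on one annulus. We may then multiply the Frobenius of the annulus by a parameter. The multiplicity is the degree of a finite map, and this degree does not depend on the parameter (\S\S\ref{sec:good}--\ref{sec:degree}). As the parameter tends to $0$ the connections become hypergeometric, and Definition~\ref{def:T} is the condition for trivial monodromy (\S\ref{sec:triangles}).

Several ingredients have earlier sources. The coordinates $\bar b_i$ are in the spirit of Chang--Diamond \cite{CD}, our normal frames play the role of the gauge bases of \cite{LLLM}, and \S\ref{sec:support} is an explicit form of the method of Cherbonnier--Colmez \cite{CC}. The triangle inequalities for hypergeometric equations are classical; they also govern Mochizuki's dormant indigenous bundles \cite{Mo}. The proof of (iii) is modeled on a formula of Chastkofsky and Jantzen \cite{Ch,Ja}.

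\subsection{Statement of AI use}
This paper was written by an AI system. Its arguments have been neither refereed nor formalized.

\subsection{Notation and further preliminaries}
Let $E/\Qp$ be a finite extension, enlarged whenever convenient, with integers $\cO_E$, uniformizer $\varpi$ and residue field $\F$. Valuations satisfy $v(p)=1$. Analytic spaces are Berkovich spaces over $E$.

\subsubsection{The variable $s$}
Choose a coordinate $T$ on the formal multiplicative group with $[p](T)=T^p+pT$. Put $s=T^{p-1}$ and $\gamma=[1+p]$. We use $(\varphi,\Gamma)$-modules for the cyclotomic $\Z_p$-extension $K_\infty/K$, so that $s$ is the variable and $\gamma$ generates $\Gamma$. Then $\varphi(s)=s(s+p)^{p-1}$, and
\begin{equation}\label{eq:gamma}
\frac{\gamma(s)}s=1-(s+p)u,\qquad \frac s{\gamma(s)}\equiv1+s-s^2\pmod{(p,s^3)},
\end{equation}
where $u\in\Z_p[[s]]$ is congruent to $1$ modulo $(p,s)$. Indeed $\gamma$ fixes the $p$-torsion points. Moreover, if $l$ is the logarithm of the formal group, then modulo $p$ we have $\gamma(T)=T+T^p/l'(T)+O(T^{3p-2})$ and $l'(T)=1+s+O(s^2)$. We put $\partial=s\,d/ds$.

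A $(\varphi,\Gamma)$-module with coefficients is a sum of $f$ factors, and $\varphi$ maps the factor $i-1$ to the factor $i$.

\subsubsection{Crystalline representations}
Let $D$ be a filtered $\varphi$-module, with factors $D_i$ and Frobenius maps $\phi_i:D_{i-1}\to D_i$. We use the following construction, numbering the factors so that the filtration on $D_i$ is the one attached to $\kappa_i$.

\begin{thm}[\cite{Be1,Be2}]\label{thm:berger}
There is a vector bundle $\cM(D)=\bigoplus\cM_i$ on the open unit disc with the following properties. The bundle $\cM_i$ agrees with $D_i\otimes\cO$ away from the iterated preimages of $-p$ under $\varphi$, and with $\sum_j(s+p)^{-j}\mathrm{Fil}^jD_i\otimes\cO$ near $-p$. It is stable under the action of $\Gamma$ that is trivial on $D_i$, and $\phi_i$ identifies $\varphi^*\cM_{i-1}$ with $\cM_i$ away from $-p$. The resulting $(\varphi,\Gamma)$-module over the Robba ring is \'etale if and only if $D=D_{\mathrm{cris}}(\rho)$ for a crystalline $\rho$, and it is then $D^\dagger_{\mathrm{rig}}(\rho)$.
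\end{thm}

In particular, the rank one module with $\varphi(e_{i-1})=s^{h_i}e_i$ in characteristic $p$ has inertial character $\prod\omega_i^{-h_i}$.

\section{Normal frames}

From now on $\au$ is a generic type with irregular set $S$ and digits $g_i$.

\subsection{Fractional exponents}
Define elements of $\frac1{q-1}\Z\subset\Z_p$ by
\[ p\alpha_{i-1}-\alpha_i=g_i,\qquad p\zeta_{i-1,1}-\zeta_{i,1}=a_{i,2},\qquad p\zeta_{i-1,2}-\zeta_{i,2}=a_{i,1}.\]
Put $\theta=10/(p-1)$. Then $\theta\le\alpha_i\le1-\theta$, and $\alpha_i$ and $1-\alpha_i$ are $p$-adic units. Also $\zeta_{i,2}-\zeta_{i,1}\equiv\alpha_i\pmod\Z$, with equality for $i\notin S$.

A \emph{frame} of a rank two module is a tuple of formal expressions $(s^{-\zeta_{i,1}}e_{i,1},s^{-\zeta_{i,2}}e_{i,2})$, where $(e_{i,1},e_{i,2})$ is a basis of the factor $i$. The $j$th coordinate of a section then has exponents in $\zeta_{i,j}+\Z$. The operators $\varphi$ and $\gamma$ act on fractional powers through the binomial series.

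By a \emph{matrix} we mean a tuple $X=(X_i)$ of $2\times2$ matrices of Laurent series with exponents in
\[ \begin{pmatrix}\Z&\Z-\alpha_i\\ \Z+\alpha_i&\Z\end{pmatrix}.\]
A \emph{monomial} is a matrix or a vector with a single term. Write $X=X_-+X_0+X_+$ according to the sign of the exponent. Then $X_0$ is diagonal, and the other exponents have absolute value at least $\theta$. In each entry, the exponents at index $i$ that are divisible by $p$ are exactly $p$ times the exponents at index $i-1$.

\begin{defn}
A matrix $Y$ is \emph{normal} if its exponents are negative and prime to $p$. A frame is \emph{normal} if its Frobenius matrix is $P=(1+Y)t$, with $Y$ normal and $t$ constant diagonal. We write $b_i$ and $c_i$ for the coefficients of $s^{-\alpha_i}E_{12}$ and $s^{\alpha_i-1}E_{21}$ in $Y_i$, and we put
\[ (\Phi X)_i=t_i\,\varphi(X_{i-1})\,t_i^{-1}.\]
\end{defn}

The matrix $G$ of $\gamma$ satisfies $G_i\gamma(P_i)=P_i\varphi(G_{i-1})$.

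\subsection{Normal frames of deformations}\label{ss:formal}
The module of $\chi_1\oplus\chi_2$ has a frame with $G=1$ and with $P=\bar t$ constant diagonal.

\begin{lemma}\label{lem:formal}
\begin{enumerate}
\item The formulas
\[ P=(1+\bar Y)\bar t,\qquad \bar Y_i=\bar b_is^{-\alpha_i}E_{12},\qquad G=1+\sum_{n\ge0}\Phi^n(\bar Y-\gamma\bar Y)\]
identify the space of tuples $(\bar b_i)$ with $\Ext^1(\chi_2,\chi_1)$. A non-split extension stays non-split on $G_{K_\infty}$.
\item Every deformation of such an extension to a complete local Noetherian $\cO_E$-algebra has a normal frame lifting this one. It is unique up to constant diagonal matrices congruent to $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider triples $(X,Y,C)$ with $X_0=0$, $Y$ normal and $C$ constant diagonal. Over $\F$ the map
\begin{equation}\label{eq:splitting}
(X,Y,C)\longmapsto X-\Phi X+Y+C
\end{equation}
is a bijection onto all matrices. For positive exponents this follows from a geometric series, and for negative exponents by induction on the order of the pole.

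The series in (i) converges because $\bar Y-\gamma\bar Y$ has positive exponents, and it defines a continuous action commuting with $\varphi$. By \eqref{eq:splitting} the extension is non-split as a $\varphi$-module if some $\bar b_i\ne0$. Since $\chi_1/\chi_2$ is neither trivial nor cyclotomic, $\Ext^1$ has dimension $f$. This proves (i).

For (ii), change the frame by $1+X$ and argue by induction along small extensions. The linear map to be inverted is \eqref{eq:splitting} plus terms that contain the factor $\bar Y$. These terms send lower triangular entries to the diagonal and diagonal entries above it, and they kill entries above the diagonal. So the map is still bijective.
\end{proof}

The formulas in (i) make sense with $\bar t$ and $\bar b$ as variables, so $\cC(\au)$ is irreducible. Suppose that $b_i$ is a unit for $i\notin S$, and write $t_i=\diag(\lambda_i,\mu_i)$. A constant diagonal change of frame, unique up to a common scalar, arranges that
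\begin{equation}\label{eq:gauge}
\lambda_i=1\quad(i\in S),\qquad \mu_i=1\quad(i\ne0),
\end{equation}
and that $b_i=1/\alpha_i$ for $i\notin S$. There remain $m+1$ entries of $t$. So the extensions with $\bar b_i\ne0$ exactly for $i\notin S$ are classified by points $\bar\bt$ of $\mathbf G_m^{m+1}$. They have only scalar endomorphisms, even on $G_{K_\infty}$. Hence $\dim\cC(\au)=m$.

Since $\Gamma$ is a pro-$p$ group, any representation that agrees with one of these extensions on $G_{K_\infty}$ is isomorphic to it.

\subsection{Normal frames on an annulus}
We work over a complete extension of $E$, and we allow the more general Frobenius
\begin{equation}\label{eq:phi}
\varphi(s^n)=\xi^{pn}s^{pn}(1+p/s)^{(p-1)n},\qquad v(\xi)\ge0,
\end{equation}
with a chosen root of $\xi$. We call $\xi^{pn}s^{pn}$ its leading term. For $y<1$ it maps the \emph{outer circle} $v(s)=y$ to the \emph{inner circle} $v(s)=p(y+v(\xi))$.

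Put $v_y(\sum h_ns^n)=\min(v(h_n)+ny)$. For real weights $\tau=(\tau_i)$ put
\[ v_{y,\tau}(X)=\min_i\min\bigl(v_y(X_{i,11}),\ v_y(X_{i,22}),\ v_y(X_{i,12})+\tau_i,\ v_y(X_{i,21})-\tau_i\bigr).\]
For column vectors, add $\tau_i/2$ in the first coordinate and subtract it in the second. The valuation of a product is at least the sum of the valuations.

We say that the \emph{gain} from $v'$ to $v''$ is at least $\delta$ if $v''\ge v'+\delta$ on matrix monomials of positive exponent, and $v'\ge v''+\delta$ on those of negative exponent.

\begin{lemma}\label{lem:normal}
Let $\vo,\vi$ be such valuations on the outer and inner circles of an annulus, with positive gain from $\vo$ to $\vi$. Let $t$ be such that $\vo(\Phi X)=\vi(X)$ for all $X$.
\begin{enumerate}
\item Suppose that a frame on the annulus has $\vo(Pt^{-1}-1)\ge\delta>0$. Then a change of frame $1+X$ with $\vo(X),\vi(X)\ge\delta$ makes it normal, with $\vo(Y)\ge\delta$, and multiplies $t$ by a matrix $1+C$ with $v(C)\ge\delta$.
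\item Two normal frames with $\vo(Y),\vo(Y')>0$, for which the entries of $t$ and $t'$ have the same valuations, differ by a constant diagonal matrix.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $X$ the valuation $\min(\vo,\vi)$. The map \eqref{eq:splitting} is then an isometry onto the matrices on the outer circle. Indeed $X_-$, $\Phi X_+$ and the non-leading terms of $\Phi X_-$ are uniformly smaller, and without them the map is the decomposition by exponents.

For (i), solve $Pt^{-1}(1+\Phi X)=(1+X)(1+Y)(1+C)$ by contraction.

For (ii), write the change of frame as $C+X$ with $X_0=0$, and put $\Phi'X=t\varphi(X)t'^{-1}$. Then
\[ X-\Phi'X+(CY'-Y\Phi'C)+(C-\Phi'C)=Y\Phi'X-XY'.\]
The isometry also holds for $\Phi'$, and it forces $X=0$.
\end{proof}

\section{The support}\label{sec:support}

In this section $\xi=1$. Let $\rhobar$ be an extension of $\chi_2$ by $\chi_1$. For a deformation with a normal frame, put $Z=G-1$ and $z=Z_0$. The commutation relation reads
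\begin{equation}\label{eq:commute}
\cE(Y,Z):=\cL(Y,Z)+Z\,\gamma Y-Y\,\Phi Z=0,\qquad \cL(Y,Z)=\gamma Y-Y+Z-\Phi Z.
\end{equation}
Define an approximate inverse of $\cL$ on a monomial $F$ of exponent $n$ by
\[ \cI F=\begin{cases}(0,\,F)&n>0,\\ \bigl(\frac{F}{(1-n)s},\,0\bigr)&n\le0,\ p\nmid n-1,\\ (-F/s^2,\,Z_F)&n\le0,\ p\mid n-1.\end{cases}\]
Here $Z_F$ is the monomial for which $\Phi Z_F$ has leading term $-F/s$. In the last case \eqref{eq:gamma} gives
\[ (\gamma-1)(-F/s^2)=-F/s+F+O(sF,\,pF/s^2),\]
which explains the definition. The map $\cI$ is a bijection from matrices to pairs $(Y,Z)$ with $Y$ normal and $b=c=z=0$.

\begin{lemma}\label{lem:determined}
Two solutions of \eqref{eq:commute} over a complete local Noetherian $\cO_E$-algebra, with $Y$ normal and with strictly upper triangular reductions, are equal if they have the same $(t,b,c,z)$.
\end{lemma}

\begin{proof}
Over $\F$ the operator $\cL\cI-1$ raises exponents. So $\cL$ is injective on pairs with $b=c=z=0$. The equation is linear on strictly upper triangular pairs, so the reductions agree. Along a small extension, the difference of the two solutions is killed by $\cL$ plus triangular terms as in Lemma~\ref{lem:formal}. It therefore vanishes.
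\end{proof}

Now let $\rho$ be a deformation over $\cO_E$, with a normal frame. Put
\[ \varepsilon=\min_i\min\bigl(1,\,v(z_i),\,v(b_ic_i)\bigr)>0,\qquad x=\varepsilon/4.\]
Choose any $w_i\in[0,\varepsilon]$ with $v(b_i)\ge w_i$ and $v(c_i)\ge\varepsilon-w_i$. Put $\tau_i=(\frac32+\alpha_i)x-w_i$, and at index $i$ define
\[ \vo=v_{x,\,\tau_i},\qquad \vm=v_{\varepsilon,\,\alpha_i\varepsilon-w_i},\qquad \vi=v_{px,\,\tau_{i+1}}.\]
Then $\vo(\Phi X)=\vi(X)$. The gain is at least $\frac32x$ from $\vo$ to $\vm$, at least $(p-4)\theta x-\frac{13}2x>2x$ from $\vm$ to $\vi$, and at least $(p-1)\theta x-5x=5x$ from $\vo$ to $\vi$. Put
\[ Z^\circ_i=z_i-\alpha_ib_is^{1-\alpha_i}E_{12}+(\alpha_i-1)c_is^{\alpha_i}E_{21}.\]

\begin{prop}\label{prop:overconvergence}
The matrix $Y$ converges for $0<v(s)\le x$, the matrix $Z$ converges for $0<v(s)\le px$, and
\[ \vo(Y)\ge\tfrac32x,\qquad \vi(Z)\ge\tfrac52x,\qquad \vm(Z-Z^\circ)>\varepsilon.\]
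\end{prop}

\begin{proof}
By \eqref{eq:gamma}, the gain $5x$ and the inequality $v(p)\ge4x$, the operator $\cL\cI-1$ raises $\vo$ by at least $x$. If $\cI F=(Y',Z')$, then
\[ \vo(Y')\ge\vo(F)-2x,\qquad \vo(Z')\ge\vo(F),\qquad \vi(Z')\ge\vo(F)-x.\]
Put $Y^\circ_i=b_is^{-\alpha_i}E_{12}+c_is^{\alpha_i-1}E_{21}+(z_{i-1}-z_i)s^{-1}$. Then $\vo(Y^\circ)\ge\frac32x$ and $\vi(Z^\circ)\ge\vo(Z^\circ)\ge\frac52x$. The first order terms of $\cE(Y^\circ,Z^\circ)$ cancel, so its outer valuation is at least $\frac72x$.

It follows that $F\mapsto F-\cE((Y^\circ,Z^\circ)+\cI F)$ is a contraction of the ball $\vo(F)\ge\frac72x$: the linear part raises the valuation of differences by $x$, and the quadratic part by $x/2$. The fixed point gives a solution of \eqref{eq:commute} that satisfies the first two bounds. For the third, the positive part of $Z-Z^\circ$ has $\vm\ge\frac72x+\frac32x$, and the negative part has $\vm\ge\frac52x+2x$.

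The iterates starting from $F=0$ have integral coefficients and strictly upper triangular reductions. So the same holds for the solution, which equals $(Y,Z)$ by Lemma~\ref{lem:determined}.
\end{proof}

Suppose that $\rho$ is crystalline, with filtered module $D$. By \cite{CC} and Theorem~\ref{thm:berger}, our frame is a frame of $\cM(D)$ near the boundary of the disc. It is in fact a frame on all of $0<v(s)\le px$. To see this, let $M$ express a basis of $\cM(D)$ in the frame, and let $P'$ be the Frobenius matrix in that basis. Then $\varphi(M_{i-1})=P_i^{-1}M_iP_i'$. So if $M^{\pm1}$ converge for $0<v(s)\le y$ with $y\le x$, they converge for $0<v(s)\le py$.

Let $\Psi_i$ express a basis of $D_i$ in the frame. Since $\Gamma$ acts trivially on $D$,
\begin{equation}\label{eq:trivial}
\Psi=G\,\gamma(\Psi).
\end{equation}

\begin{prop}\label{prop:support}
If $\rho$ is crystalline, then $\varepsilon=1$. If its weights at $i$ are $(0,0)$, then $v(b_i)>1$ and $v(c_i)>1$. In particular Theorem~\ref{thm:technical}(i) holds.
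\end{prop}

\begin{proof}
Suppose that $\varepsilon<1$. Take $y$ slightly larger than $\varepsilon$, and let $v'$ be the valuation on $v(s)=y$ with weights $\alpha_i\varepsilon-w_i+(\alpha_i-\frac12)(y-\varepsilon)$. By continuity $v'(Z-Z^\circ)>y$. The off-diagonal terms of $Z_i^\circ$ have valuation at least $(\varepsilon+y)/2$, with equality for both if $v(b_ic_i)=\varepsilon$.

The operator $\gamma-1$ raises $v'$ by at least $y$. So \eqref{eq:trivial} gives
\begin{equation}\label{eq:small}
v'(Z_i^\circ\psi)\ge v'(\psi)+y
\end{equation}
for each column $\psi$ of $\Psi_i$. Taking determinants in \eqref{eq:trivial} also gives $v(\tr z_i)\ge y$.

If $v(z_i)=\varepsilon$ for some $i$, then both entries of $z_i$ have valuation $\varepsilon$, and $Z^\circ_i$ raises $v'$ by exactly $\varepsilon$. Otherwise $v(b_ic_i)=\varepsilon$ for some $i$, and $Z_i^\circ$ raises $v'$ by exactly $(\varepsilon+y)/2$. Both contradict \eqref{eq:small}. Hence $\varepsilon=1$.

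If the weights at $i$ are $(0,0)$, then $\Psi_i$ is invertible at the fixed point $-p$ of $\gamma$. So $Z_i$ vanishes there. If $v(b_i)\le1$, we may choose $w_i=v(b_i)$. By Proposition~\ref{prop:overconvergence}, a single monomial then dominates $Z_{i,12}$ on the circle $v(s)=1$, so this entry has no zero on the circle. This is a contradiction. For $c_i$, choose $w_i=1-v(c_i)$ instead.
\end{proof}

For the rest of the paper, suppose that $\bar b_i\ne0$ exactly for $i\notin S$. Let $R$ be the universal deformation ring of $\rhobar$. Normalize its normal frame by \eqref{eq:gauge} and by $b_i=1/\alpha_i$ for $i\notin S$, and let $\bt'\in R^{m+1}$ be the remaining entries of $t$. By Lemma~\ref{lem:determined}, $R$ is topologically generated by $\bt'$, the entries of the $z_i$, the $c_i$, and the $b_i$ with $i\in S$.

Let $R^{\ru'}$ be the crystalline quotient of $R$ for a type $\ru'$ with irregular set $S'$. It is reduced and $\cO_E$-flat. If it is non-zero, its special fiber is equidimensional of dimension $f-\#S'+1$ \cite{Ki1}.

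\begin{cor}\label{cor:nilpotent}
The entries of all $z_i$, all the products $b_ic_i$, and the elements $b_i,c_i$ with $i\in S'$ are nilpotent in $R^{\ru'}/\varpi$.
\end{cor}

\begin{proof}
Each of these elements has valuation at least $1$ at every $\Qpbar$-point. So its quotient by $p$ is integral over $R^{\ru'}$ \cite[Prop.~7.3.6]{dJ}.
\end{proof}

\section{Good frames}\label{sec:good}

Fix $\ru$ with irregular set $S$. After twisting both $\ru$ and $\au$, we may assume that $r_i=(k_i,0)$. A filtered module $D$ then consists of planes $D_i$, isomorphisms $\phi_i$, and lines $L_i\subset D_i$ for $i\notin S$. We do not assume that it is weakly admissible.

\subsection{A family of connections}
Let $\cB$ be the punctured closed unit disc with coordinate $\xi^{1/(2(q-1))}$. Let $\bD\subset\mathbf G_m^{m+1}$ be the open residue polydisc of the point $\bar\bt$ attached to $\rhobar$. We use the Frobenius \eqref{eq:phi} on the annulus
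\[ 1-\ell\le v(s)\le p/4,\qquad \ell=\tfrac34+v(\xi),\]
with the valuations
\[ \vo=v_{1-\ell,\ \alpha_i(1-\ell)+\ell/2},\qquad \vm=v_{1,\ \alpha_i},\qquad \vi=v_{p/4,\ 3/8+\alpha_{i+1}/4}.\]
For $\xi=1$ these are the valuations of \S\ref{sec:support} with $\varepsilon=1$ and all $w_i=0$. The gain is at least $\ell/2$ from $\vo$ to $\vm$, and at least $\theta(p/4-1)-\frac58>\frac32$ from $\vm$ to $\vi$.

A point $(\xi,\bt)\in\cB\times\bD$ determines units $\lambda_i,\mu_i$ subject to \eqref{eq:gauge}. We put
\begin{equation}\label{eq:t}
t_i=\diag(\xi^{\alpha_i-1/2}\lambda_i,\ \mu_i),
\end{equation}
so that $\vo(\Phi X)=\vi(X)$.

Consider a frame of the bundles $D_i\otimes\cO+(s+p)^{-k_i}L_i\otimes\cO$ on the annulus, the second term being omitted for $i\in S$. Let $\Psi_i$ express $D_i$ in this frame. It is holomorphic, and its determinant is $(s+p)^{k_i}$ times a unit. Define $B$ on the annulus, and $P$ on the outer circle, by
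\begin{equation}\label{eq:Psi}
\partial\Psi+B\Psi=0,\qquad \Psi_i\phi_i=P_i\,\varphi(\Psi_{i-1}).
\end{equation}
If the frame is normal, then
\begin{equation}\label{eq:connection}
\partial Y+B(1+Y)=(1+Y)\,J\,\Phi B,\qquad J=\frac{\partial\varphi(s)}{\varphi(s)}=p+\frac{p(1-p)}{s+p}.
\end{equation}
Note that $J$ has valuation at least $\frac34$ on the outer circle.

There is a unique decomposition $B=H+X$ with $X$ holomorphic and
\[ H_i=\frac p{s+p}\begin{pmatrix}d_i&\beta_is^{1-\alpha_i}/p\\ \beta_i's^{\alpha_i}&d_i'\end{pmatrix}.\]
The valuation $\vm(H)$ is the least valuation of the $d_i,d_i',\beta_i,\beta_i'$. For $i\in S$ we have $H_i=0$. For $i\notin S$ the exponents at $-p$ are $0$ and $k_i$, so $d_i+d_i'=k_i$ and $d_id_i'+\beta_i\beta_i'=0$. When $\beta_i=1$ for all $i\notin S$, the matrix $H$ is therefore determined by $d=(d_i)_{i\notin S}$.

\begin{defn}\label{def:good}
A frame is \emph{good} if it is normal, $t$ has the form \eqref{eq:t} with $\bt\in\bD$, we have $\beta_i=1$ for $i\notin S$, and
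\[ \vo(Y)>\tfrac13,\qquad \vi(B)>-\tfrac5{12},\qquad \vm(H)>-\tfrac1{100}.\]
\end{defn}

By Lemma~\ref{lem:normal}(ii), a good frame for given $(D,\xi)$ is unique up to a scalar. In particular $D$ then has only scalar endomorphisms. Since $Y$ has negative exponents, the second formula in \eqref{eq:Psi} extends a good frame \emph{outward}, to the region $v(s)>1/p-v(\xi)$.

Put $v^*(Y,X)=\min(\vo(Y),\,\vo(X),\,\vi(X)+\frac34)$.

\begin{prop}\label{prop:family}
Let $(\xi,\bt)\in\cB\times\bD$, and let $H$ be determined by $d$ with $v(d)\ge-\frac1{100}$. Then \eqref{eq:connection} has a unique solution with $Y$ normal, $B=H+X$ and $v^*(Y,X)\ge\frac13$. Its coefficients are analytic in $(\xi,\bt,d)$, and it has the following properties.
\begin{enumerate}
\item We have $v^*(Y-Y^\circ,X)\ge\frac9{20}$, where now
\[ Y_i^\circ=\frac{\beta_i}{\alpha_i}s^{-\alpha_i}E_{12}+\frac{p\beta_i'}{1-\alpha_i}s^{\alpha_i-1}E_{21}.\]
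\item Define diagonal matrices $e_i$ by $pe_{i-1}-e_i=\diag(d_i,d_i')$. As $\ell\to\infty$, we have $\vm(X_i+pe_{i-1})\to\infty$, uniformly in $(\bt,d)$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\cL'(Y,X)=\partial Y+X-J\Phi X$. We claim that $\cL'$ is a bijection onto the matrices on the outer circle, and that
\begin{equation}\label{eq:loss}
v^*(Y,X)\ge\vo(\cL'(Y,X))-\tfrac14.
\end{equation}
Let $F$ be a monomial of exponent $n$. If $n\ge0$, assign to it the pair $(0,F)$. If $n<0$ is prime to $p$, assign $(F/n,0)$. If $n<0$ is divisible by $p$, let $X$ be the monomial for which $\Phi X$ has leading term $-F/p$. Then
\[ -J\Phi X=F+\frac Fp\sum_{j\ge1}h_j(p/s)^j,\qquad h_j\in\Z_p,\]
and we choose the monomial $Y$ so that $\partial Y$ cancels the term $j=1$.

This assignment extends to a bijection from matrices to pairs, and it lowers the valuation by at most $\frac14$. Its composite with $\cL'$ differs from the identity by an operator that raises $\vo$ by at least $\frac12$. The claim follows.

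We have $\vo(H),\vo(Y^\circ)\ge\ell/2-\frac1{50}>\frac7{20}$ and $\vi(H)\ge-\frac1{50}$. So on the ball $v^*\ge\frac13$, each of $Y$, $B$ and $J\Phi B$ has outer valuation at least $\frac13$. Write \eqref{eq:connection} as
\begin{equation}\label{eq:fixed}
\cL'(Y,X)=-H+J\Phi H-BY+YJ\Phi B.
\end{equation}
Since $\frac13>\frac14$, the associated iteration is a contraction. The error in \eqref{eq:fixed} at $(Y^\circ,0)$ has valuation at least $\frac7{10}$. This proves existence, uniqueness and (i). The iteration converges uniformly, which gives analyticity.

For (ii), take negative parts in \eqref{eq:fixed}. On the inner circle $H+X_0+X_+$ has no negative exponents. So the negative part of $J\Phi(H+X_0+X_+)$ has valuation at least $\ell-\frac1{50}$. Now \eqref{eq:loss} gives
\[ v^*(Y,X_-)\ge\min\bigl(\ell/2-\tfrac1{50},\ \vo(Y)+\tfrac13\bigr)-\tfrac14,\]
and hence $v^*(Y,X_-)\to\infty$. Also $\vm(X_+)\ge\ell/2$. Finally, the constant term of \eqref{eq:connection} reads
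\[ X_{i,0}=p\bigl(X_{i-1,0}+\diag(d_{i-1},d'_{i-1})\bigr)+o(1).\]
It follows that $X_{i,0}=-pe_{i-1}+o(1)$.
\end{proof}

\subsection{Two uniform bounds}
The first bound shows that the strict inequalities of Definition~\ref{def:good} always hold with room to spare.

\begin{lemma}\label{lem:gap}
For a good frame, $(Y,X)$ is the solution of Proposition~\ref{prop:family}, and $v(d)\ge0$. Conversely, if $v(d)\ge0$, then that solution satisfies the inequalities of Definition~\ref{def:good}.
\end{lemma}

\begin{proof}
Equation \eqref{eq:connection} gives $\vo(B)>\frac13$, so $v^*(Y,X)\ge\frac13$. Consider the valuation whose radius and weights are halfway between those of $\vm$ and $\vi$. By Proposition~\ref{prop:family}(i) and the gain $\frac32$, it is positive on $B_i-\diag(d_i,d_i')$. Since $\partial$ does not lower valuations and $\partial\psi=-B_i\psi$ has a non-zero solution, one of $d_i,d_i'$ is integral. Their sum is $k_i$, so both are. The converse follows from Proposition~\ref{prop:family}(i).
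\end{proof}

We view elements of $D_i$ as column vectors through $\Psi_i$. A monomial of such a vector is \emph{dominant} if its valuation is minimal.

\begin{lemma}\label{lem:exponents}
There is a constant $n_0$, depending only on $p$, $f$ and the $k_i$, with the following property. For every good frame and every non-zero $\psi\in D_i$, the dominant exponents of $\psi$ for $\vi$ and for $\vo$ lie in $[-n_0,n_0]$.
\end{lemma}

\begin{proof}
Let $\Delta=p/4-1+\ell$. For a vector monomial of exponent $n$,
\begin{equation}\label{eq:slope}
\Delta(n-1)\le\vi-\vo\le\Delta(n+1).
\end{equation}
So an inner dominant exponent of $\psi$ exceeds an outer one by at most $2$. For $\psi\in D_{i-1}$, formula \eqref{eq:Psi} gives
\begin{equation}\label{eq:period}
\vo(\phi_i\psi)=\vi(\psi)+\tfrac12v(\det t_i),
\end{equation}
and it shows that the outer dominant exponents of $\phi_i\psi$ are $p$ times the inner dominant exponents of $\psi$. It therefore suffices to treat $\vi$.

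Given a dominant monomial of $\psi$, choose $\psi'\ne0$ in the same plane with no term in that position. Then $\psi,\psi'$ is an orthogonal basis. In particular only finitely many dominant exponents occur in each plane. If $\psi$ had a dominant exponent $n<-1$, those of $\phi\psi$ would be at most $pn+2<n$, and iteration would produce infinitely many. So all of them are at least $-1$.

Let $\vol_i^{\mathrm{in}}$ and $\vol_i^{\mathrm{out}}$ be the least valuations of the $2\times2$ minors of the array of monomials of a fixed basis of $D_i$. They are the valuations of its wedge for the induced norms on $\wedge^2D_i$. Let $n_i$ be the largest inner dominant exponent in $D_i$. Apply the construction above to a monomial of this exponent, and pair it with a dominant monomial of $\psi'$. The resulting minor is dominant, so \eqref{eq:slope} gives
\[ \vol_i^{\mathrm{in}}-\vol_i^{\mathrm{out}}\ge\Delta(n_i-3).\]

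The unit $\det\Psi_i/(s+p)^{k_i}$ has a dominant exponent $\delta_i$, and $\delta_i+k_i=p\delta_{i-1}$. So the $\delta_i$ depend only on the $k_i$. By \eqref{eq:period} and the determinant of \eqref{eq:Psi},
\[ \sum_i(\vol_i^{\mathrm{in}}-\vol_i^{\mathrm{out}})=\sum_i\bigl(v_{p/4}(\det\Psi_i)-v_{1-\ell}(\det\Psi_i)\bigr)\le\Delta\sum_i(\delta_i+k_i).\]
Since every $n_i\ge-1$, this bounds the $n_i$.
\end{proof}

Interpolate the weights linearly between the outer and inner circles. The valuation of $\psi$ is then a concave function of $v(s)$. By the lemma, it is Lipschitz with constant $n_0+1$.

\section{Deforming the Frobenius}\label{sec:degree}

Let $\cP$ be the moduli space of filtered modules $D$ with only scalar endomorphisms. Such a module amounts to a plane with an automorphism $\phi$ and $m$ lines. Either some line is not $\phi$-stable, or $\phi$ is scalar and three of the lines are distinct. So $\cP$ is covered by charts $\mathbf A^1\times\mathbf G_m\times(\mathbf P^1)^{m-1}$ and $\GL_2\times(\mathbf P^1)^{m-3}$, each with a universal family. It is a smooth scheme of dimension $m+1$, possibly not separated.

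Let $\cG\subset\cP^{\mathrm{an}}\times\cB$ be the set of points $(D,\xi)$ that have a good frame over some complete extension of their residue field.

\begin{thm}\label{thm:finite}
The set $\cG$ is open, the functions $\bt$ and $d$ are analytic on it, and $(\xi,\bt):\cG\to\cB\times\bD$ is finite and flat.
\end{thm}

We use ultraproducts of valued fields in the metric sense: bounded families, modulo those tending to zero. A bounded family of points of an analytic affine space converges along an ultrafilter to the point defined by the ultraproduct.

\begin{proof}
\textbf{Descent.} Let a point of $\cG$ have completed residue field $\Omega_0$ and a good frame over $\Omega$. Scale the frame so that one Laurent coefficient of $\Psi$, for bases defined over $\Omega_0$, equals $1$. The proof of Lemma~\ref{lem:normal}(ii) works over the Banach algebra $\Omega\mathbin{\widehat\otimes}_{\Omega_0}\Omega$. Together with the normalizations, it shows that the two pullbacks of the frame agree. So every coefficient $h$ satisfies $h\otimes1=1\otimes h$, and the frame is defined over $\Omega_0$.

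\medskip
\textbf{Openness.} Near the point, choose bases of the $D_i$ adapted to the lines. They trivialize the bundles. Extend the good frame slightly outward, and approximate it by Laurent polynomials whose coefficients are analytic near the point. Approximate $\bt$ in the same way.

On a small affinoid neighborhood we obtain a frame with $v(\beta_i-1)>0$ for $i\notin S$, which satisfies the three strict inequalities with $Pt^{-1}-1$ in place of $Y$. Make it normal by Lemma~\ref{lem:normal}(i). The iteration converges uniformly, so the result is analytic. The change of frame is congruent to $1$ for each of $\vo,\vm,\vi$, so it preserves the inequalities and the congruences on the $\beta_i$. A constant diagonal change congruent to $1$ now makes the frame good. Hence $\cG$ is open, and $\bt$ and $d$ are analytic.

By Lemma~\ref{lem:gap}, the values $(\xi,\bt,d)$ determine $P$ and $B$, and hence $D$. In particular $\cG$ is separated.

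\medskip
\textbf{Compactness.} Take an ultrafilter on the preimage of a compact subset of $\cB\times\bD$. By Lemma~\ref{lem:gap}, $(\xi,\bt,d)$ has a limit over the ultraproduct with $v(d)\ge0$. The matrices $Y$ and $B$ converge coefficientwise to the corresponding solution of Proposition~\ref{prop:family}.

After enlarging the fields, choose bases of the $D_i$ that are orthonormal for $\vi$, as in the proof of Lemma~\ref{lem:exponents}. By the Lipschitz bound and \eqref{eq:period}, the matrices $\Psi$ and $\phi_i^{\pm1}$ are uniformly bounded. The outward extensions of $\Psi$ are then uniformly bounded too. Let $D$ and $\Psi$ now denote the limits.

The limit $\Psi$ converges for $1/p-v(\xi)<v(s)<p/4$ and satisfies \eqref{eq:Psi} wherever both sides are defined. Since it converges on the outer circle, the second formula in \eqref{eq:Psi} shows that it converges on the inner circle. Its columns are linearly independent, because by Lemma~\ref{lem:exponents} the dominant minors lie in a fixed finite set of positions.

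The differential equation now shows that $\det\Psi_i$ is $(s+p)^{k_i}$ times a unit. The sections in $L_i$ still vanish to order $k_i$ at $-p$. So $\Psi$ defines a frame for $D$, which is good by Lemma~\ref{lem:gap}. Thus the ultrafilter converges in $\cG$.

\medskip
\textbf{Conclusion.} The space $\cG$ has no boundary over $\cB$, and therefore none over $\cB\times\bD$. So the map is proper. The function $d$ takes finitely many values on each fiber and separates its geometric points, so the fibers are finite. Hence the map is finite \cite[Cor.~3.3.8]{Berk}. It is flat because its source and target are regular of the same dimension.
\end{proof}

Since $\cB\times\bD$ is connected, the map has a degree, which we denote by $\deg\cG$.

\section{Triangles}\label{sec:triangles}

\subsection{The hypergeometric limit}
We recall some classical facts. Over a field of characteristic $0$, consider the second order Fuchsian equation with singularities $0,-p,\infty$ and the following local data: exponents $x_1,x_2$ at $0$; exponents $0,k$ at $-p$, with $k$ a positive integer; and growth $s^{y_1},s^{y_2}$ at $\infty$. Here $y_1+y_2=x_1+x_2+k-1$.

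\begin{lemma}\label{lem:hyper}
The coefficient of the logarithmic term in a normalized solution at $-p$ is a non-zero constant times
\[ \prod_{j=0}^{k-1}(y_1-x_1-j)(y_2-x_1-j).\]
The following conditions are equivalent.
\begin{enumerate}
\item There are bases of formal Laurent series solutions at $-p$ and at $\infty$.
\item There is a basis of solutions that are Laurent polynomials in $s$.
\item The exponents are integers, and $|x_1-x_2|$, $k$, $|y_1-y_2|$ satisfy the strict triangle inequalities.
\end{enumerate}
When they hold, exactly one factor of the product vanishes.
\end{lemma}

\begin{proof}
The coefficients of a solution $s^{x_1}\sum h_j(1+s/p)^j$ satisfy
\[ (j+1)(j+1-k)h_{j+1}=(j+x_1-y_1)(j+x_1-y_2)h_j,\]
which gives the first assertion. To see that (i) implies (ii), descend to a subfield of $\mathbf C$; two of the local monodromies generate the monodromy group. The converse is clear.

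Suppose that the exponents are integers. Exchanging $x_1$ and $x_2$ permutes the factors up to sign, so we may take $A=x_2-x_1\ge0$ and $C=y_2-y_1\ge0$. Then $y_1-x_1=(k-1+A-C)/2$ and $y_2-x_1=(k-1+A+C)/2$. So there is no logarithm at $-p$ if and only if $|A-C|<k$, and a second factor vanishes only if $A+C<k$. The same criterion at the other two singular points completes the proof.
\end{proof}

\begin{prop}\label{prop:degree}
We have $\deg\cG=\#\cT(\ru,\au)$.
\end{prop}

\begin{proof}
For $i\notin S$, eliminate $\psi_2$ from the system $\partial\psi+B_i\psi=0$ of Proposition~\ref{prop:family}. Since $\beta_i=1$, the equation for $s^{-\zeta_{i,1}}\psi_1$ has exponents $0,k_i$ at $-p$. Let $N_i(\xi,\bt,d)$ be the coefficient of its logarithmic term. It is a polynomial in $d_i$ and finitely many Taylor coefficients of $X_i$, and it vanishes on $\cG$. By Proposition~\ref{prop:family}(ii), as $\ell\to\infty$ it converges uniformly to the corresponding function $N_i^\infty(d)$ for
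\[ B_i^\infty=H_i-pe_{i-1}.\]

The system $B_i^\infty$ has exponents $e_i$ at $0$ and growth $s^{pe_{i-1}}$ at $\infty$. Write
\[ e_i=\diag(\zeta_{i,1}+\nu_{i,2},\ \zeta_{i,2}+\nu_{i,1}).\]
Then $\nu_i=p\nu_{i-1}$ for $i\in S$. The sums $\nu_{i,1}+\nu_{i,2}$ do not depend on $d$, and the $\nu_{i,2}$ with $i\notin S$ are affine coordinates on the space of $d$.

For $i\notin S$ the scalar equation of $B_i^\infty$ is singular only at $0,-p,\infty$. Using the unknowns $(\psi_1,s^{1-\alpha_i}\psi_2)$ at $0$ and $(\psi_1,s^{-\alpha_i}\psi_2)$ at $\infty$, we see that it is the equation of Lemma~\ref{lem:hyper} with
\[ (x_2,x_1)=\nu_i+(1,0),\qquad (y_2,y_1)=q_i\nu_{i^-}+a_i.\]
So the conditions of that lemma hold for all $i\notin S$ exactly when $\nu\in\cT(\ru,\au)$. Write $d^\nu$ for the corresponding value of $d$; its entries are integers.

\medskip
\textbf{Every limit is some $d^\nu$.} Take a sequence in $\cG$ with $\ell\to\infty$, choose bases orthonormal for $\vi$ as before, and pass to an ultraproduct. The Lipschitz bound gives $v_y(\Psi)\ge-C(1+|y|)$ with a uniform constant $C$. So the limit of $\Psi$ converges for $v(s)<p/4$, and its exponents are bounded above. Its columns are independent solutions for $B^\infty$. Also $N^\infty(d)=0$. By Lemma~\ref{lem:hyper}, the limit of $d$ is some $d^\nu$.

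Fix small disjoint closed balls around the points $d^\nu$. It follows that, for $\ell_0$ large, the part of $\cG$ with $\ell>\ell_0$ is a disjoint union of open and closed pieces $\cG^\nu$, according to the ball containing $d$. It remains to show that each piece has degree $1$.

\medskip
\textbf{Each piece has degree at most $1$.} Exactly one factor of $N_i^\infty$ vanishes at $d^\nu$, and it has the form $\pm q_i\nu_{i^-,2}-\nu_{i,2}+\text{const}$. These linear forms are independent, as one sees modulo $p$. So $N^\infty$ has invertible Jacobian at $d^\nu$. If the ball is small and $\ell$ is large, then $d\mapsto N(\xi,\bt,d)$ is injective on it. Hence each geometric fiber of $\cG^\nu$ has at most one point. Since $\cG^\nu$ is reduced and the characteristic is $0$, its degree is at most $1$.

\medskip
\textbf{Each piece is non-empty.} Take $d=d^\nu$. Let $D_i$ be the solution space of $B_i^\infty$, and let $L_i$ be the line of solutions that vanish to order $k_i$ at $-p$. The solutions are finite sums of monomials with the exponents required of a frame. Considering lowest and highest terms, we find bases $h_i^0s^{e_i}$ and $h_i^\infty s^{pe_{i-1}}$ of $D_i$, where $h^0-1$ has positive exponents and $h^\infty-1$ has negative exponents.

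Fix $\bt$, and let $\phi_i$ send the basis $h^0_{i-1}s^{e_{i-1}}$ to $h_i^\infty s^{pe_{i-1}}t_i\,\xi^{pe_{i-1}}$. Then
\[ P_it_i^{-1}=h_i^\infty\,(1+p/s)^{(1-p)e_{i-1}}\,(\Phi h^0)_i^{-1}.\]
Keep the weights, but move the outer and inner circles to $v(s)=1-\ell/2$ and $v(s)=p/4+p\ell/2$. The gains between each of these and $\vm$ are at least $\theta\ell/2$. So $Pt^{-1}\to1$ on the new outer circle as $\ell\to\infty$.

Make the frame normal by Lemma~\ref{lem:normal}(i) on the new annulus, and extend it outward to the original outer circle by \eqref{eq:Psi}. Then $\vo(Y)$, $\vm(B-B^\infty)$ and $\vi(B-B^\infty)$ tend to $\infty$, while $\vi(B^\infty)\ge0$. After a constant diagonal change close to $1$, the frame is good and its parameter $d$ is close to $d^\nu$.
\end{proof}

\subsection{The Grothendieck group}
For $(x,y)\in\Z^2$ put $\ch(x,y)=(A^xB^y-A^yB^x)/(A-B)$, where $A,B$ are variables. Let $\cR$ be the tensor product over $i\notin S$ of the rings of symmetric Laurent polynomials in $A_i,B_i$ over $\Z$. Let $\mathrm{Fr}$ be the endomorphism $(A_{i^-},B_{i^-})\mapsto(A_i^{q_i},B_i^{q_i})$.

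Brauer characters give a surjection from $\cR$ onto the Grothendieck ring of $\GL_2(\F_q)$. It kills the ideal generated by the elements $\mathrm{Fr}(h)-h$, and it sends $\ch(\ru)=\prod_{i\notin S}\ch(r_i)$ to $[V(\ru)]$.

\begin{prop}\label{prop:trace}
The classes of the restricted types with irregular set $S$ form a basis of the Grothendieck group. For generic $\au$ we have $m_\au(\ru)=\#\cT(\ru,\au)$.
\end{prop}

\begin{proof}
For one index, with $\mathrm{Fr}$ the substitution of $Q$th powers, we have
\begin{equation}\label{eq:identity}
\ch(Q\nu+a)=\ch(a)\,\mathrm{Fr}\ch(\nu+(1,0))+\ch(a_2+Q,a_1)\,\mathrm{Fr}\ch(\nu).
\end{equation}
Indeed, both sides behave alike under $\nu\mapsto\nu+(1,1)$, satisfy the same second order recurrence in $\nu_1$, and agree at $\nu=(0,0)$ and $\nu=(-1,0)$.

If a gap exceeds $q_i$, applying \eqref{eq:identity} and removing $\mathrm{Fr}$ lowers the sum of the gaps. So the restricted types span the quotient of $\cR$ by the ideal above. There are $q(q-1)$ of them up to equivalence, and this is the rank of the Grothendieck group. Hence they form a basis, and the quotient is the Grothendieck ring.

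The ring $\cR$ is free over $\mathrm{Fr}(\cR)$. A basis is given by the restricted $\ch(\au')$ with each $a'_{i,2}$ in a fixed set of representatives modulo $q_i$. Choose the representatives to include $\au$, and let $\mathrm{Fr}(\pi(h))$ be the coefficient of $\ch(\au)$ in $h$.

For $h\in\cR$, let $\mathrm{Tr}(h)$ be the trace of $h'\mapsto\pi(hh')$ in the basis of irreducible characters. This is a finite sum, since $\pi$ divides exponents by the $q_i$ up to a bounded error. The identity $\pi(h\,\mathrm{Fr}(h'))=\pi(h)h'$ and cyclicity of the trace give $\mathrm{Tr}(h\,\mathrm{Fr}(h'))=\mathrm{Tr}(hh')$. So $\mathrm{Tr}$ factors through the Grothendieck group.

Since $a_{i,1}\not\equiv a_{i,2}\pmod{q_i}$, formula \eqref{eq:identity} shows that $\pi$ sends $\prod\ch(q_i\nu_{i^-}+a_i)$ to $\prod\ch(\nu_i+(1,0))$. It kills the irreducible characters that are not of this form up to sign. When $\ch(\nu_{i^-}+(1,0))$ is non-zero, it has the same sign as $\ch(q_i\nu_{i^-}+a_i)$. The Clebsch--Gordan rule now gives
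\[ \mathrm{Tr}(\ch(\ru))=\#\cT(\ru,\au).\]

It remains to evaluate this for restricted $\ru$. Let $\nu\in\cT(\ru,\au)$ and put $n_i=\nu_{i,1}-\nu_{i,2}$, so that $n_i\ne-1$. Genericity and the triangle inequality give
\[ q_i\bigl(|n_{i^-}+1|-1\bigr)+10\le|q_in_{i^-}+\gap(a_i)|<q_i+|n_i+1|.\]
Taking $|n_{i^-}+1|$ maximal shows that every $n_i$ is $0$ or $-2$, and the second inequality excludes $-2$. The conditions then say that $r_i+\nu_i=a_i+q_i\nu_{i^-}$ with $\nu_{i,1}=\nu_{i,2}$. There is one solution if $\ru$ is equivalent to $\au$, and none otherwise. Hence $\mathrm{Tr}(\ch(\ru))=m_\au(\ru)$ for all $\ru$.
\end{proof}

\section{The main theorems}

Parts (i) and (iii) of Theorem~\ref{thm:technical} are Propositions~\ref{prop:support} and~\ref{prop:trace}. For (ii) we compare $R^\ru$ with the fiber $\cG_1$ of $\cG$ over the point $1\in\cB$.

\begin{prop}\label{prop:points}
The functor $D_{\mathrm{cris}}$ gives a bijection from the $\Qpbar$-points of $R^\ru$ to those of $\cG_1$. Under this bijection $\bt'$ is an analytic function on $\cG_1$, and $v(\bt'-\bt)\ge\frac3{40}$.
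\end{prop}

\begin{proof}
Let $\rho$ be a point of $R^\ru$. By Proposition~\ref{prop:support}, $\varepsilon=1$ and $v(c_i)\ge1$ for all $i$. So Proposition~\ref{prop:overconvergence} applies with all $w_i=0$. It gives $\vo(Y)\ge\frac38$, $\vm(Z)\ge1$ and $\vi(Z)\ge\frac58$.

On the middle and inner circles, $\log\gamma=h\,\partial$ with $h=-(s+p)$ up to terms of valuation greater than $1$. The operator $G\gamma-1$ raises $\vm$ by at least $1$ and $\vi$ by at least $\frac58$, so its logarithm does too. This logarithm satisfies the Leibniz rule, and it kills $\Psi$ by \eqref{eq:trivial}. So it equals $h(\partial+B)$. It follows that
\[ \vi(B)\ge-\tfrac38,\qquad \vm(B)\ge0,\qquad \vm\bigl((s+p)B+Z^\circ\bigr)>1.\]
In particular $\beta_i\equiv\alpha_ib_i=1$ for $i\notin S$. A constant diagonal change congruent to $1$ makes the frame good. The resulting map on points is injective because $\rhobar$ has only scalar endomorphisms.

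Conversely, let $D\in\cG_1(\Qpbar)$. By Proposition~\ref{prop:family}(i), all coefficients of $Y-Y^\circ$ have valuation at least $\frac9{20}-\frac38=\frac3{40}$. So $P$ is integral and reduces to the Frobenius matrix of $\rhobar$. Applying $\varphi$ repeatedly extends the good frame to a frame of $\cM(D)$ up to the boundary. By Theorem~\ref{thm:berger}, $D$ comes from a crystalline representation. The frame gives a $G_{K_\infty}$-stable lattice in it with reduction $\rhobar|_{G_{K_\infty}}$.

This reduction has only scalar endomorphisms, so such a lattice is unique up to scaling. It is therefore $G_K$-stable, and its reduction is $\rhobar$ by \S\ref{ss:formal}. This proves surjectivity. Finally, the two normalizations of the frame differ by monomials in the $\alpha_ib_i$ with $i\notin S$. These are analytic on $\cG_1$ and satisfy $v(\alpha_ib_i-1)\ge\frac3{40}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:technical}(ii)]
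Let $R_0$ be the power series ring over $\cO_E$ in $m+1$ variables, mapped to $R$ by $\bt'-[\bar\bt]$. The family defining $\cC(\au)$ identifies $\Spec R_0/\varpi$ with the locus in $\Spec R/\varpi$ where $z$, $c$ and the $b_i$ with $i\in S$ vanish. This locus is a formal branch of $\cC(\au)$, and by Corollary~\ref{cor:nilpotent} it contains the support of $R^\ru/\varpi$. In particular $R^\ru$ is finite over $R_0$.

Up to power series variables, $R^\ru/\varpi$ is a versal ring of $\Xbar(\ru)$ \cite[Prop.~4.8.10]{EG}. So the multiplicity of $\cC(\au)$ is the length of $R^\ru/\varpi$ at the generic point of $\Spec R_0/\varpi$. By $\cO_E$-flatness this is the generic rank of $R^\ru$ over $R_0$. Since $R^\ru$ is reduced, the rank is the number of $\Qpbar$-points in a general fiber of $\bt'$.

Consider the maps $\bt+\vartheta(\bt'-\bt):\cG_1\to\bD$ for $|\vartheta|\le1$. By Proposition~\ref{prop:points}, they all give the same preimage of any sufficiently large closed polydisc in $\bD$, and this preimage is affinoid. So they form a proper family with finite fibers, which is finite and flat as in Theorem~\ref{thm:finite}. Hence $\bt'$ has the same degree as $\bt$. As $\cG_1$ is smooth, its general fiber has $\deg\cG$ points. Proposition~\ref{prop:degree} completes the proof.
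\end{proof}

This proves Theorem~\ref{thm:main} and Corollary~\ref{cor:lifts}.

\begin{proof}[Proof of Theorem~\ref{thm:poset}]
By Theorem~\ref{thm:main}, $\au$ is generic. Choose $\rhobar\in\cC(\au)\cap\cU$ with $\bar b_i\ne0$ exactly for $i\notin S$.

Let $j\in S$, let $i$ be the next index outside $S$, and put $Q=p^{i-j}$. Write $\gap(a_i)=Qu+u'$ with $0<u'<Q$. Up to equivalence, $\au$ is a merger at $j$ of exactly two restricted types. Their gaps at $(j,i)$ are
\begin{equation}\label{eq:split}
(u,\ u')\qquad\text{and}\qquad(u+1,\ Q-u').
\end{equation}
Let $\au'$ be either of them, with irregular set $S'$ and associated powers $q'_h$. By genericity, $\gap(a'_h)\le q_h'-2$ for $h\notin S'$.

Let $\cF(\au')$ be the family of $\varphi$-modules over $\Fpbar((s))$ with matrices
\[ A_h\diag(s^{a'_{h,2}},s^{a'_{h,1}})\quad(h\notin S'),\qquad 1\quad(h\in S'),\]
in ordinary bases, where $A_h\in\GL_2$. The substitution $s\mapsto s^{q'_h}$, followed by conjugation by the diagonal matrix, is $s$-adically contracting on matrices divisible by $s$. Hence the family has a unique $\Gamma$-action that is trivial modulo $s$, and it defines a morphism to $\cX$.

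A general $A_h$ is a lower unipotent matrix times an upper triangular one. A constant change of basis and the same contraction remove the lower unipotent factors. So the general member of $\cF(\au')$ is an extension of the characters attached to $\au'$. If $\au'$ is generic, it is the general point of $\cC(\au')$ in the form of Lemma~\ref{lem:formal}. All of this applies to $\cF(\au)$ too.

Taking $A_j$ to be a suitable permutation matrix, and composing the Frobenius maps from $j$ to $i$, gives every member of $\cF(\au)$. So $\rhobar$ occurs in $\cF(\au')$. Therefore the general member of $\cF(\au')$ lies in $\cU$, the type $\au'$ is generic, and $\cC(\au)\subseteq\cC(\au')$. By induction on the number of mergers, this proves the `if' direction.

Conversely, suppose that $\rhobar\in\cZ(\au')$ for a restricted $\au'$ with irregular set $S'$. Then $S'\subseteq S$ by Corollary~\ref{cor:nilpotent}; put $n=\#(S\smallsetminus S')$. Apply \eqref{eq:split} at each index of $S\smallsetminus S'$, separating the lowest digits first. Since $u'\ne Q-u'$, this gives $2^n$ inequivalent restricted types with irregular set $S'$. Each has $\au$ as an iterated merger, so each of their loci contains $\rhobar$. It suffices to show that at most $2^n$ such loci contain $\rhobar$.

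By Corollary~\ref{cor:nilpotent}, the support of $R^{\au'}/\varpi$ lies in the union of $2^n$ closed subschemes of $\Spec R/\varpi$ that depend only on $S'$. On each of them $z=0$, $c_i=0$ for $i\notin S$, $b_i=c_i=0$ for $i\in S'$, and one of $b_i,c_i$ vanishes for each remaining $i$. Each is the spectrum of a quotient of a power series ring over $\F$ in $m+1+n$ variables, and $m+1+n=\dim R^{\au'}/\varpi$. So one of them is a component of $\Spec R^{\au'}/\varpi$. By Theorem~\ref{thm:main}, inequivalent types $\au'$ cannot share such a component. This gives the required bound.
\end{proof}

\begin{thebibliography}{LLLM}
\bibitem[Ba1]{Ba1} R.~Bartlett, \emph{Degenerations of products of flag varieties and applications to the Breuil--M\'ezard conjecture}, arXiv:2108.04094.
\bibitem[Ba2]{Ba2} R.~Bartlett, \emph{Irreducibility of some crystalline loci with irregular Hodge--Tate weights}, arXiv:2311.11989.
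\bibitem[BBH+]{BBH} R.~Bellovin, N.~Borade, A.~Hilado, K.~Kansal, H.~Lee, B.~Levin, D.~Savitt and H.~Wiersema, \emph{Irregular loci in the Emerton--Gee stack for $\GL_2$}, arXiv:2309.13665.
\bibitem[Be1]{Be1} L.~Berger, \emph{Limites de repr\'esentations cristallines}, Compos. Math. 140 (2004).
\bibitem[Be2]{Be2} L.~Berger, \emph{\'Equations diff\'erentielles $p$-adiques et $(\varphi,N)$-modules filtr\'es}, Ast\'erisque 319 (2008).
\bibitem[Berk]{Berk} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, AMS, 1990.
\bibitem[BGK]{BGK} B.~Bhatt, T.~Gee and M.~Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance}, arXiv:2607.08660.
\bibitem[BM]{BM} C.~Breuil and A.~M\'ezard, \emph{Multiplicit\'es modulaires et repr\'esentations de $\GL_2(\Z_p)$ et de $\mathrm{Gal}(\Qpbar/\Qp)$ en $\ell=p$}, Duke Math. J. 115 (2002).
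\bibitem[CEGS]{CEGS} A.~Caraiani, M.~Emerton, T.~Gee and D.~Savitt, \emph{The geometric Breuil--M\'ezard conjecture for two-dimensional potentially Barsotti--Tate Galois representations}, Algebra Number Theory 19 (2025).
\bibitem[CD]{CD} S.~Chang and F.~Diamond, \emph{Extensions of rank one $(\varphi,\Gamma)$-modules and crystalline representations}, Compos. Math. 147 (2011).
\bibitem[Ch]{Ch} L.~Chastkofsky, \emph{Projective characters for finite Chevalley groups}, J. Algebra 69 (1981).
\bibitem[CC]{CC} F.~Cherbonnier and P.~Colmez, \emph{Repr\'esentations $p$-adiques surconvergentes}, Invent. Math. 133 (1998).
\bibitem[dJ]{dJ} A.~J. de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).
\bibitem[DS]{DS} F.~Diamond and S.~Sasaki, \emph{A Serre weight conjecture for geometric Hilbert modular forms in characteristic $p$}, J. Eur. Math. Soc. 25 (2023).
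\bibitem[EG]{EG} M.~Emerton and T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. 215, Princeton, 2023.
\bibitem[FLH]{FLH} T.~Feng and B.~Le Hung, \emph{Mirror symmetry and the Breuil--M\'ezard conjecture}, arXiv:2310.07006.
\bibitem[GK]{GK} T.~Gee and M.~Kisin, \emph{The Breuil--M\'ezard conjecture for potentially Barsotti--Tate representations}, Forum Math. Pi 2 (2014).
\bibitem[GLS]{GLS} T.~Gee, T.~Liu and D.~Savitt, \emph{The Buzzard--Diamond--Jarvis conjecture for unitary groups}, J. Amer. Math. Soc. 27 (2014).
\bibitem[Ja]{Ja} J.~C. Jantzen, \emph{Zur Reduktion modulo $p$ der Charaktere von Deligne und Lusztig}, J. Algebra 70 (1981).
\bibitem[KLS]{KLS} K.~Kansal, B.~Levin and D.~Savitt, \emph{Inclusions between $p$-bounded crystalline loci in dimension two}, arXiv:2607.26305.
\bibitem[Ki1]{Ki1} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
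\bibitem[Ki2]{Ki2} M.~Kisin, \emph{The Fontaine--Mazur conjecture for $\GL_2$}, J. Amer. Math. Soc. 22 (2009).
\bibitem[LLLM]{LLLM} D.~Le, B.~Le Hung, B.~Levin and S.~Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).
\bibitem[Ma]{Ma} K.~Matsumoto, \emph{On the classicality theorem and its applications to the automorphy lifting theorem and the Breuil--M\'ezard conjecture in some $\GL_2(\mathbf Q_{p^2})$ cases}, preprint, 2025.
\bibitem[Mo]{Mo} S.~Mochizuki, \emph{Foundations of $p$-adic Teichm\"uller theory}, AMS/IP Stud. Adv. Math. 11, 1999.
\bibitem[Pa]{Pa} V.~Pa\v sk\=unas, \emph{On the Breuil--M\'ezard conjecture}, Duke Math. J. 164 (2015).
\end{thebibliography}
\end{document}
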